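\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb,geometry}
\usepackage[colorlinks=true,linkcolor=black,citecolor=red]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\TF}{\mathrm{TF}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\up}{\uparrow}
\newcommand{\dn}{\downarrow}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\fH}{\mathfrak{H}}
\DeclareMathOperator{\tr}{Tr}
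\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\arccot}{arccot}

\begin{document}

\title{The Huang--Yang expansion for a dilute inhomogeneous Fermi gas}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider $N$ trapped fermions of spin $1/2$, with $\hbar=N^{-1/3}$ and a repulsive interaction of range $N^{-\beta}$. For every $\beta>1/3$ we expand the shift of the ground state energy due to the interaction. The trap only has to be locally Lipschitz, and hard cores are allowed. For $W^{2,\infty}_{\rm loc}$ traps, the Thomas--Fermi formula with its scattering length correction, known for $\beta<34/81$, follows in the optimal range $1/3<\beta<1$. For $\beta<2/3$ we also obtain the next term, which combines the Huang--Yang correction with a deformation of the density. The Huang--Yang formula for the homogeneous gas of hard spheres is a corollary. The proof differentiates the energy with respect to the interaction and computes the derivative from the eigenvalue equation.
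\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Motivation and context}

Huang and Yang \cite{HY} predicted that an unpolarized Fermi gas of hard spheres of diameter $a$, at low density $\rho$, has the energy per unit volume
\begin{equation}\label{HY}
e(\rho)=\tfrac35(3\pi^2)^{2/3}\rho^{5/3}+2\pi a\rho^2+c_{\rm HY}\,a^2\rho^{7/3}+o(\rho^{7/3}),\qquad c_{\rm HY}=\tfrac{12}{35}(11-2\log 2)(3\pi^2)^{1/3}.
\end{equation}
For other repulsive interactions, $a$ stands for the scattering length. Lieb, Seiringer and Solovej \cite{LSS} proved the first two terms, hard cores included; see also \cite{FGHP}. Giacomelli, Hainzl, Nam and Seiringer \cite{GHNS1,GHNS2} obtained the third term for square-integrable interactions. An ultra-dilute regime on the torus is treated in \cite{CWZ}, and a two-dimensional upper bound that covers hard discs in \cite{HSS}. To our knowledge, \eqref{HY} has remained open for hard spheres.

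The inhomogeneous problem was considered by Gamet \cite{Gamet}, for the Hamiltonian
\begin{equation}\label{HN}
H_N=\sum_{j=1}^N\big(-\hbar^2\Delta_j+V(x_j)\big)+N^{2\beta-2/3}\sum_{j<k}w\big(N^\beta(x_j-x_k)\big),\qquad \hbar=N^{-1/3}.
\end{equation}
The gas is dilute exactly when $\beta>1/3$. The main theorem of \cite{Gamet} states that the ground state energy satisfies
\begin{equation}\label{two}
E(N)=NE^{\TF}+2\pi a_wN^{4/3-\beta}\int(\rho^{\TF})^2+o(N^{4/3-\beta})
\end{equation}
for $1/3<\beta<34/81$. There $w$ is continuous, $V\in W^{3,\infty}_{\rm loc}$, and the derivatives of $V$ obey growth conditions. The lower bound is proved for $\beta<1/2$, and a larger range is conjectured. Here we treat the whole dilute range and go one order further.

\subsection{Main result}

We assume throughout that
\begin{equation}\tag{$H$}\label{H}
\begin{cases}
V:\R^3\to[0,\infty)\text{ is locally Lipschitz and tends to $+\infty$ at infinity},\\
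w:\R^3\to[0,\infty]\text{ is measurable, radial, compactly supported and not a.e.\ zero.}
\end{cases}
\end{equation}
Let $E(N)$ be the infimum of the quadratic form \eqref{HN} over normalized vectors of $\fH_N=\bigwedge^NL^2(\R^3;\mathbb C^2)$. As in \cite{Gamet}, the spin populations are thus optimized. Let $E_0(N)$ be the same quantity for $w=0$. The scattering length and the Thomas--Fermi energy are
\[
4\pi a_w=\inf_{f\to1}\int|\nabla f|^2+\tfrac12w|f|^2,\qquad
E^{\TF}=\min_{\rho\ge0,\ \int\rho=1}\int\tfrac35(3\pi^2)^{2/3}\rho^{5/3}+V\rho .
\]
The minimizer is $\rho^{\TF}=(3\pi^2)^{-1}(\mu^{\TF}-V)_+^{3/2}$. Finally, we set
\[
B_1[\rho]=2\pi\int\rho^2,\qquad
B_2[\rho]=c_{\rm HY}\int\rho^{7/3}-4(3\pi^2)^{1/3}\left(\int\rho^{7/3}-\frac{\big(\int\rho^{4/3}\big)^2}{\int\rho^{1/3}}\right).
\]

\begin{theorem}[Main result: expansion in the whole dilute range]\label{main}
Under \eqref{H}, for every $\beta>1/3$,
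\[
E(N)=E_0(N)+a_wB_1[\rho^{\TF}]N^{4/3-\beta}+a_w^2B_2[\rho^{\TF}]N^{5/3-2\beta}+o(N^{5/3-2\beta})+O(N^{1-\beta}\log N).
\]
\end{theorem}

\begin{theorem}[Thomas--Fermi form and its range of validity]\label{mainTF}
Assume \eqref{H} and $V\in W^{2,\infty}_{\rm loc}$. Then $E_0(N)=NE^{\TF}+O(N^{1/3}\log N)$. Consequently \eqref{two} holds for $1/3<\beta<1$, and for $1/3<\beta<2/3$ we have
\begin{equation}\label{three}
E(N)=NE^{\TF}+a_wB_1[\rho^{\TF}]N^{4/3-\beta}+a_w^2B_2[\rho^{\TF}]N^{5/3-2\beta}+o(N^{5/3-2\beta}).
\end{equation}
For $V(x)=1+|x|^2$, \eqref{two} is false for every $\beta\ge1$ and \eqref{three} is false for every $\beta>2/3$.
\end{theorem}

\begin{corollary}[Huang--Yang formula with hard cores]\label{cor}
Let $w$ be as in \eqref{H}. Let $e(\rho)$ be the ground state energy per unit volume of $\sum_j-\Delta_j+\sum_{j<k}w(x_j-x_k)$ for spin $1/2$ fermions, in the thermodynamic limit at total density $\rho$. Then \eqref{HY} holds as $\rho\to0$, with $a=a_w$.
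\end{corollary}

\begin{remark}[Comments on the results]~
\begin{itemize}
\item With $E_0(N)$ in place of $NE^{\TF}$, formula \eqref{two} holds for all $\beta>1/3$. Its failure for $\beta\ge1$ comes from the non-interacting gas alone.
\item The second part of $B_2$ is the energy gained by adapting the density to the mean field. It vanishes when the density is constant on its support.
\item For smooth traps at a non-critical energy, the sharp remainder $O(N^{1/3})$ for $E_0(N)$ follows from \cite{HR}. For $W^{3,\infty}_{\rm loc}$ traps without that condition, \cite{Mik} gives $O(N^{4/9})$.
\item We do not decide whether \eqref{three} holds at the endpoint $\beta=2/3$, and we give no rate for the $o(\cdot)$ terms.\hfill$\diamond$
\end{itemize}
\end{remark}

\subsection{Plan of the paper}

At distances much smaller than the inter-particle distance, the pair density of a ground state should equal $f^2$ times a constant, where $f$ is the zero-energy scattering solution. Up to normalization, this constant is the contact of Tan \cite{Tan}, which is the derivative of the energy with respect to the scattering length. We prove this relation and compute the contact to first order. The Hellmann--Feynman formula then gives the upper and the lower bound together.

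In Section~\ref{s2} we pass to microscopic units. In Section~\ref{s3} we bound the reduced densities of the ground state pointwise, by differential inequalities in the spirit of \cite{HO}. We deduce that $w$ can be replaced by a weak potential with the same scattering length. Such a replacement is made for upper bounds, by a Jastrow factor, in \cite{HSS}; ours works in both directions and in any volume. In Section~\ref{s4} we compute the contact for the weak potential. There we use particle-hole variables as in \cite{FGHP}, a count of excitations as in \cite{GS}, and the representation of energy denominators by time integrals from \cite{GHNS1}. Appendix~\ref{app} contains the one-body estimates.

\section{Preliminaries}\label{s2}

\subsection{Scattering length}

Let $v\ge0$ be bounded, radial and compactly supported, and put $g_v=8\pi a_v$ and $\Gamma(r)=(8\pi|r|)^{-1}$. Let $f$ solve $(-2\Delta+v)f=0$ with $f\to1$ at infinity. It is radial and satisfies \cite[Appendix C]{LSSY}
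\begin{equation}\label{scat}
0<f\le1,\qquad \int vf=g_v,\qquad 1-f=\Gamma*(vf)\le \frac{a_v}{|r|},\qquad 0\le f'\le\frac{a_v}{|r|^2}.
\end{equation}
Moreover $f=1-a_v/|r|$ outside any centered ball that contains the support of $v$. We write $F_u=(-2\Delta+v)^{-1}(uf)$, so that $0\le F_u\le\Gamma*u$ for $u\ge0$. Along a $C^1$ path of such potentials, differentiation gives
\begin{equation}\label{dot}
\dot g_v=\int\dot vf^2,\qquad \dot f=-F_{\dot v}.
\end{equation}

\subsection{Microscopic units}

When lengths are measured in units of $\hbar$, the trap varies slowly and the scattering length is small. We isolate the properties that we need. Fix $C_0,C_1\ge0$ and put $K=C_1+C_*$, where $C_*\ge17$ is the universal constant of Lemma~\ref{add}. Until the proof of Theorem~\ref{main} in Section~\ref{concl}, $V$ denotes a potential such that
\begin{equation}\tag{$A$}\label{A}
\begin{cases}
0\le V\le K+3,\quad |\nabla V|\le\eps,\quad V=K+3\text{ outside a bounded set},\\
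V\le C_1\text{ on a ball of volume }N/2,\\
\Omega=\{V<K+2\}\text{ has volume at most }C_0N.
\end{cases}
\end{equation}
Let $\varrho=(6\pi^2)^{-1}(\mu_0-V)_+^{3/2}$, with $\mu_0$ fixed by $\int\varrho=N/2$. Then $\mu_0\le K-1$, $\varrho\le C$ and $|\nabla\varrho|\le C\eps$. Given $a>0$, we set
\[
g=8\pi a,\qquad \theta=\eps\log(1/\eps),\qquad \alpha=a+\theta,\qquad b=\alpha^{3/5},\qquad h_0=-\Delta+V,\qquad h=h_0+g\varrho .
\]
We call $v\geq 0$ \emph{admissible} if it is bounded, radial, supported in the centered ball $B_b$, and $a_v\le a$. For such $v$, let
\[
H_n[v]=\sum_{j=1}^n(h-g_v\varrho)_j+\sum_{j<k}v(x_j-x_k)\quad\text{on }\fH_n,\qquad E[v]=\inf\operatorname{spec}H_N[v].
\]
If $a_v=a$, the one-body operator is simply $h_0$. We denote by $E_0$ and $E_h=E[0]$ the sums of the $N$ lowest eigenvalues of $h_0$ and $h$, counted with spin.

We always take $N$ large and $a$, $\eps$ small. Constants depend only on $C_0$ and $C_1$, unless a subscript indicates otherwise. The notation $o(\cdot)$ refers to $\alpha\to0$ and is uniform in $N$, $V$ and $v$. In particular, no estimate depends on $\|v\|_\infty$. The three results of the introduction will follow from the next statement and from the appendix.

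\begin{proposition}[Microscopic form of the expansion]\label{micro}
If $v$ is admissible and $a_v=a$, then
\[
E[v]=E_0+aB_1[2\varrho]+a^2B_2[2\varrho]+o(Na^2)+O(Na\theta).
\]
\end{proposition}

\begin{lemma}[Cost of an additional particle]\label{add}
For admissible $v$ and $1\le n\le N$, the operator $H_n[v]$ has a ground state. Its energy $e_n$ satisfies $e_n\le e_{n-1}+K-1$, where $e_0=0$.
\end{lemma}
\begin{proof}
We argue by induction. Let $\Psi$ be a ground state of $H_{n-1}[v]$. Averaging over the ball concentric to the one in \eqref{A} and of half its radius, we find a point $z$ such that $B(z,3/20)$ contains at most $1/2$ particle in expectation. Let $0\le\chi\le1$ be smooth, vanish on $B(z,1/10)$ and equal $1$ outside $B(z,3/20)$. With $F=\prod_j\chi(x_j)$ we have $\|F\Psi\|^2\ge1/2$ and
\begin{equation}\label{IMS}
\langle F\Psi,(H_{n-1}[v]-e_{n-1})F\Psi\rangle=\int|\nabla F|^2|\Psi|^2 .
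\end{equation}
The right side is bounded by a universal constant. A particle added in $B(z,1/20)$ does not interact with the others, and costs at most $C_1$ plus a universal constant. This gives the inequality and fixes $C_*$. By the HVZ theorem, the essential spectrum of $H_n[v]$ starts at $e_{n-1}+K+3$. Hence $e_n$ is an eigenvalue.
\end{proof}

\begin{lemma}[Decay outside the trap]\label{agmon}
Let $\varphi\in H^1(\R^3)$ take values in a Hilbert space and solve $(h_0+\mathcal B(x))\varphi=\lambda\varphi$, where $\mathcal B(x)\ge0$ is an operator and $0\le\lambda\le K$. Then
\[
\int_{V\ge\lambda+2}|\varphi|^2\le Ce^{-1/\eps}\|\varphi\|^2 .
\]
If $a_v=a$ and $Ne^{-1/\eps}$ is small, imposing Dirichlet conditions on $\partial\Omega$ raises $E[v]$ and $E_0$ by at most $CNe^{-1/\eps}$.
\end{lemma}
\begin{proof}
Let $\Phi=\exp\big(\min\{(V-\lambda-1)_+,1\}/(2\eps)\big)$. Testing the equation against $\Phi^2\varphi$ gives
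\[
\int(V-\lambda)\Phi^2|\varphi|^2\le\int|\nabla\Phi|^2|\varphi|^2\le\frac14\int_{V>\lambda+1}\Phi^2|\varphi|^2 ,
\]
which implies the first claim. By Lemma~\ref{add}, this claim applies with $\lambda=K-1$ to an $N$-body ground state, viewed as a function of its first variable. The second claim follows from the $N$-body version of \eqref{IMS}, with $\chi=\min\{(K+2-V)_+,1\}$.
\end{proof}

\subsection{Some general notation}\label{notation}

Let $c_\sigma(x)$ be the annihilation operators. To a normalized $\Psi\in\fH_N$ we associate
\[
\psi_k(x_1,\dots,x_k)=\big(c_{\sigma_k}(x_k)\cdots c_{\sigma_1}(x_1)\Psi\big)_{\sigma_1,\dots,\sigma_k}\in\mathbb C^{2^k}\otimes\fH_{N-k},\qquad \psi=\psi_2 .
\]
The norm of this space is written $|\cdot|$. Thus $|\psi_k|^2$ is the $k$-particle density, a symmetric function. The norm $\|\cdot\|$ and the corresponding scalar product include an integration over one point of $\R^3$; for instance $\|\psi_1\|^2=N$. If $F$ is a function of $(x,y)$, then $F(r)$ denotes the function $X\mapsto F(X+r/2,X-r/2)$.

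Let $\gamma_s(x)=(4\pi s)^{-3/2}e^{-|x|^2/4s}$. An operator $T$ on $L^2(\R^6)$ is \emph{$s$-dominated} if its kernel is bounded by $C\gamma_s(x-x')\gamma_s(y-y')$. In this case
\begin{equation}\label{dom}
\|(TF)(r)\|\le C\big(\gamma_{2s}*\|F(\cdot)\|\big)(r).
\end{equation}
By the Trotter formula, $e^{-s(h_x+h_y)}$ and $e^{-s(h_x+h_y+v(x-y))}$ are $s$-dominated.

A real function $A$ of $h$ is \emph{smoothing} if $|A|\le Ce^{-sh}$ for some $s>0$. Since the potential is bounded, $A$, $\Delta A$ and, by interpolation, $\nabla A$ are then bounded from $L^2$ to $L^2\cap L^\infty$. We write $[A]=\sup_x\|A(x,\cdot)\|_{L^2}$. The operator $c_\sigma(A,x)=\int A(x,y)c_\sigma(y)\dd y$ has norm at most $[A]$, by the Pauli principle. Hence
\begin{equation}\label{pauli}
\|(A\otimes A')\psi(r)\|\le C\min\big\{[A']\,\|A\psi_1\|,\ [A]\,\|A'\psi_1\|\big\},
\end{equation}
and likewise with derivatives on $A$ or $A'$. By the Schur test, the pointwise product of the kernels of $A$ and $A'$, possibly translated, defines an operator of norm at most $[A][A']$ on vector-valued $L^2$.

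We shall use
\[
\Pi=\one(h\le K),\qquad \Theta=\Pi\otimes\Pi,\qquad \psi^<=\Theta\psi,\qquad \xi=\psi-\psi^<,\qquad \phi=\psi^<(0).
\]
By \eqref{pauli}, $\psi^<(r)$, $\nabla_r\psi^<(r)$, $\Delta_r\psi^<(r)$, $\nabla_X\phi$ and $\Delta_X\phi$ all have norm at most $C\sqrt N$. The equal-spin components of $\phi$ vanish.

\section{Reduction to a soft interaction}\label{s3}

Let $v_0=\kappa\one_{B_b}$ have scattering length $a$. Then $a/b=1-\tanh(y)/y$ with $y=b\sqrt{\kappa/2}$. Since $a/b$ is small, $\int v_0\le Ca$. The goal of this section is the following comparison.

\begin{proposition}[Dependence on the scattering length only]\label{univ}
If $v$ is admissible and $a_v=a$, then $|E[v]-E[v_0]|\le CNab^2$.
\end{proposition}

Until Section~\ref{c3}, $v$ is any admissible potential and $\Psi$ is any ground state of $H_N[v]$. The eigenvalue equation reads
\begin{equation}\label{eq}
\Big(\sum_{i\le k}\big(h_i+W(x_i)\big)+\sum_{i<j\le k}v(x_i-x_j)+\cM\Big)\psi_k=0,\qquad W(x)=-g_v\varrho(x)+\sum_jv(x-z_j).
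\end{equation}
Here the $z_j$ are the variables of $\fH_{N-k}$, and $\cM=H_{N-k}[v]-E[v]$. We have $h+W\ge-\Delta$, and $\cM\ge-k(K-1)$ by Lemma~\ref{add}.

\subsection{Densities of the ground state}

Let $\nu(x)^2=\int e^{-2\langle x-y\rangle}|\psi_1(y)|^2\dd y$, where $\langle x\rangle=\sqrt{1+|x|^2}$. Then $\|\nu\|^2\le CN$, $|\nabla\nu|+|\Delta\nu|\le C\nu$, and $\nu(x)\le e^{|x-y|}\nu(y)$.

\begin{lemma}[Pointwise bounds]\label{dens}
We have $|\psi_1|\le C\nu$, and $|\psi_k|\le C\nu(x_1)f(x_1-x_2)$ for $2\le k\le4$.
\end{lemma}
\begin{proof}
Step 1. Fix $y_1,\dots,y_k$, and put $\varpi=\prod_je^{-\langle x_j-y_j\rangle}$ and $m_k=\int\varpi^2|\psi_k|^2$. Testing \eqref{eq} against $\varpi^2\psi_k$ gives $\int|\nabla(\varpi\psi_k)|^2\le Cm_k$. Take the Fourier transform of $\varpi\psi_k$ in $x_k$. The frequencies larger than $L$ contribute at most $CL^{-2}m_k$. At each frequency, the transform is an annihilation operator of bounded norm applied to the weighted $\psi_{k-1}$. The remaining frequencies therefore contribute at most $CL^3m_{k-1}$. For $L$ large we get $m_k\le Cm_{k-1}$, and so $m_k\le Cm_1=C\nu(y_1)^2$.

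Step 2. For $k\geq2$, Kato's inequality $\Delta|\psi_k|\ge\re\langle\psi_k/|\psi_k|,\Delta\psi_k\rangle$ and \eqref{eq} give
\begin{equation}\label{sub}
\big(-\Delta+v(x_1-x_2)-C\big)|\psi_k|\le0 .
\end{equation}
The same holds without $v$ for $k=1$. The local $L^2$--$L^\infty$ estimate for subsolutions and Step 1 yield $|\psi_k|\le C\nu(x_1)$.

Step 3. Put $r=x_1-x_2$ and $X=(x_1+x_2)/2$. Since $f'\ge0$,
\begin{equation}\label{barrier}
(-2\Delta+v)\big(f(r)(1-L|r|^2)\big)\ge12Lf(r).
\end{equation}
For a large constant $L$, the function $f(r)(1-L|r|^2)\nu(X)$ is thus a supersolution of \eqref{sub} on the set $\{|r|^2<1/(2L)\}$. The operator in \eqref{sub} is coercive on this set by the Poincar\'e inequality, so the maximum principle holds. On its boundary and outside it, $f\ge1/2$ and Step 2 applies. This proves the claim.
\end{proof}

\subsection{The pair function at short distance}

For $k=1,2$ we rewrite \eqref{eq} as
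\[
(h+\cM)\psi_1=-J,\qquad \cL\psi=-\cJ,\qquad \cL=h_x+h_y+\cM,
\]
where $J=W\psi_1$, $\cJ=v\psi+\cJ'$ and $\cJ'=(W(x)+W(y))\psi$.

\begin{lemma}[Size of the sources]\label{source}
Let $0<s\le1$ and let $T$ be $s$-dominated. For all $r$,
\begin{equation}\label{s1}
\|e^{-sh}J\|+\|(T\cJ')(r)\|\le Ca\sqrt N\,s^{-3/4}.
\end{equation}
If $A$ is smoothing, then
\begin{equation}\label{s2eq}
\|(A\otimes A)\cJ(r)\|\le Ca\sqrt N\,[A]\big(s^{-3/4}\|Ae^{sh}\|+[A]\big).
\end{equation}
In particular, $\|\Theta\cJ(r)\|\le Ca\sqrt N$.
\end{lemma}
\begin{proof}
Fix $x$ and $y'$, and let $|\varphi|\le\gamma_s(x-\cdot)$. Consider
\[
\Xi=\sum_j\int\varphi(x')v(x'-z_j)\psi(x',y')\dd x' .
\]
In $|\Xi|^2$, the diagonal terms involve $\psi_3(x',y',z)$ and the other terms involve $\psi_4(x',y',z,z')$. In each factor, apply Lemma~\ref{dens} to the pair of variables that appears in $v$. By Young's inequality and \eqref{scat},
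\[
|\Xi|\le C\big\|(|\varphi|\nu)*(vf)\big\|_{L^2}+C\big\|(|\varphi|\nu)*(vf)\big\|_{L^1}\le Cas^{-3/4}\nu(x).
\]
The part $g_v\varrho$ of $W$ contributes at most $Ca\nu(x)$. Integrating against $\gamma_s(y-y')$ bounds the term $W(x)\psi$ of $\cJ'$. The term $W(y)\psi$ and the function $J$ are treated in the same way. This proves \eqref{s1}.

Next, $c_\tau(y)W(x)=(W(x)+v(x-y))c_\tau(y)$, and therefore
\[
\cJ_{\sigma\tau}(x,y)=c_\tau(y)J_\sigma(x)-c_\sigma(x)J_\tau(y)-v(x-y)\psi_{\sigma\tau}(x,y).
\]
After applying $A\otimes A$, the first two terms have norm at most $C[A]\|AJ\|$. By the Schur test, the third has norm at most $[A]^2\int v(r')\|\psi(r')\|\dd r'\le Ca\sqrt N[A]^2$.
\end{proof}

\begin{lemma}[Factorization of the pair function]\label{fact}
We have
\begin{equation}\label{high}
\|\Pi^\perp\psi_1\|\le Ca\sqrt N,\qquad \|\xi(r)\|\le C\sqrt N\,\big(a+1-f(r)\big),
\end{equation}
and $\|\psi(r)-f(r)\phi\|\le Cb\sqrt N$ for $|r|=2b$.
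\end{lemma}
\begin{proof}
On the range of $\Pi^\perp$ we have $h+\cM\ge1$. Duhamel's formula gives
\[
\|\Pi^\perp\psi_1\|\le e^{-1}\|\Pi^\perp\psi_1\|+C\int_0^1\|e^{-sh}J\|\dd s,
\]
and the first bound follows from \eqref{s1}. Similarly,
\[
\xi=e^{-\cL}\xi-\int_0^1e^{-s\cL}(v\psi+\cJ'-\Theta\cJ)\dd s .
\]
Since $1-\Theta=\Pi^\perp\otimes1+\Pi\otimes\Pi^\perp$, the first term is $O(a\sqrt N)$ by \eqref{pauli}. By Lemma~\ref{source}, so are the terms with $\cJ'$ and $\Theta\cJ$. By \eqref{dom} and Lemma~\ref{dens}, the remaining term is at most $C\sqrt N\,\Gamma*(vf)=C\sqrt N(1-f)$.

Now let $\eta=\psi-f\psi^<$. By \eqref{high}, $\|\eta(r)\|\le Ca\sqrt N(1+|r|^{-1})$. The scattering equation gives
\[
(\cL+v)\eta=-\cJ'+f\,\Theta\cJ+4\nabla f\cdot\nabla_r\psi^< .
\]
We apply Duhamel's formula for $\cL+v$ on $[0,1]$, and use $\int_0^1\gamma_{2s}(r)\dd s\le Ce^{-|r|}/|r|$. For $|r|=2b$ we find
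\[
\|\eta(r)\|\le Ca\sqrt N+C\sqrt N\int\frac{e^{-|r-r'|}}{|r-r'|}\frac{a}{|r'|^2}\dd r'\le Ca\sqrt N\log(1/b)\le Cb\sqrt N .
\]
Finally, $\|\psi^<(r)-\phi\|\le C|r|\sqrt N$.
\end{proof}

\subsection{The contact}

Let $R=2b$ and $\zeta(r)=\re\langle\phi,\psi(r)\rangle$, and let $\bar\zeta$ be the spherical mean of $\zeta$. We define
\[
\cZ=\bar\zeta(R)/f(R),\qquad \cC=\cZ-\tfrac12\|\phi\|^2 .
\]
Both are $O(N)$, because $f(R)\ge1/2$.

\begin{lemma}[Expectation of a short range observable]\label{contact}
On $B_R$ we have $|\bar\zeta-\cZ f|\le CNb^2$. If $u\ge0$ is bounded, radial and supported in $B_b$, then
\begin{equation}\label{cont}
\Big|\Big\langle\Psi,\sum_{j<k}u(x_j-x_k)\Psi\Big\rangle-\cC\int uf^2\Big|\le CN\Big(b^2\int uf^2+\int_{B_R}F_u\Big).
\end{equation}
\end{lemma}
\begin{proof}
The expectation equals $\frac12\int u(r)\|\psi(r)\|^2\dd r$.

$\bullet$ We start with the lower bound. Write $h_x+h_y=-2\Delta_r-\frac12\Delta_X+\text{a bounded function}$, and pair $\cL\psi=-\cJ$ with $\phi$. We claim that
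\begin{equation}\label{zeta}
|(-2\Delta+v)\zeta|\le CN\quad\text{on }B_R .
\end{equation}
Indeed, $\Delta_X$ and $\cM$ can be moved onto $\phi$. Here $\|\Delta_X\phi\|\le C\sqrt N$, and $\cM\phi=-\big((h_x+h_y)\psi^<+\Theta\cJ\big)(0)$ obeys the same bound. Moreover $|c_\sigma(z)\phi(X)|\le C|\psi_1(z)|$, so that
\[
|\langle\phi(X),W(x)\psi(x,y)\rangle|\le Ca|\phi(X)|\nu(x)+C\int v(x-z)\nu(z)|\psi_3(x,y,z)|\dd z .
\]
By Lemma~\ref{dens}, the integral over $X$ is $O(Na)$. This proves \eqref{zeta}.

Let $\mathcal G$ be the inverse of $-2\Delta+v$ on $B_R$ with Dirichlet conditions. The function $\bar\zeta-\cZ f$ vanishes on $\partial B_R$. Hence $|\bar\zeta-\cZ f|\le CN\mathcal G1\le CNb^2$. Also, $\int uf\,\mathcal G1=\int_{B_R}\mathcal G(uf)\le\int_{B_R}F_u$. It remains to integrate the inequality $\|\psi(r)\|^2\ge2f\zeta-f^2\|\phi\|^2$ against $u/2$.

$\bullet$ For the upper bound, let $M(r)^2$ be the spherical mean of $\|\psi(r)\|^2$. Apply Kato's inequality in the variable $r$ to $\psi(Or)$, regarded as an $L^2$ function of $X$ and of the rotation $O$. Since $-\Delta_X\ge0$, we get $(-2\Delta+v-C)M\le0$. The barrier \eqref{barrier} then gives
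\[
M(r)\le(1+Cb^2)f(r)M(R)/f(R)\quad\text{on }B_R .
\]
By Lemma~\ref{fact},
\[
M(R)^2=2f(R)\bar\zeta(R)-f(R)^2\|\phi\|^2+O(Nb^2)=2f(R)^2\cC+O(Nb^2).
\]
The upper bound follows.
\end{proof}

\subsection{Conclusion}\label{c3}

\begin{proof}[Proof of Proposition~\ref{univ}]
For $t\in[0,1]$, there is a unique $\varsigma(t)\in[0,1]$ such that $v_t=tv+\varsigma(t)v_0$ has scattering length $a$. By \eqref{dot} and the implicit function theorem, $\varsigma$ is $C^1$, decreases from $1$ to $0$, and satisfies
\[
\int vf_t^2=|\dot\varsigma|\int v_0f_t^2\le Ca|\dot\varsigma| .
\]
The function $E[v_t]$ is Lipschitz. Wherever it is differentiable, its derivative is the ground state expectation of the pair potential $v-|\dot\varsigma|v_0$. Apply \eqref{cont} with $u=v$ and with $u=|\dot\varsigma|v_0$. The terms containing $\cC$ cancel. Moreover $F_v=-\dot f_t+|\dot\varsigma|F_{v_0}$, and $\int_{B_R}F_{v_0}\le Cab^2$. Therefore
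\[
\Big|\frac{\mathrm d}{\mathrm dt}E[v_t]\Big|\le CN\Big(ab^2|\dot\varsigma|-\int_{B_R}\dot f_t\Big).
\]
We integrate over $t$ and use $\int_{B_R}(f_0-f_1)\le\int_{B_R}a/|r|\le Cab^2$.
\end{proof}

\section{Energy of the soft gas}\label{s4}

We now compute the energy for the potential $v_0$.

\begin{proposition}[Second order energy]\label{soft}
We have
\[
E[v_0]=E_h-g\int\varrho^2+c_{\rm HY}\,a^2\int(2\varrho)^{7/3}+o(Na\alpha).
\]
\end{proposition}

Throughout, $v=tv_0$ with $0\le t\le1$. By \eqref{scat}, $1-f\le Ca/b$ and $\int v=g_v(1+O(a/b))$. By \eqref{high}, a ground state satisfies
\begin{equation}\label{flat}
\|\psi(r)-\phi\|\le C\sqrt N(a/b+b)\le C\sqrt N\alpha^{2/5}\qquad\text{for }|r|\le b .
\end{equation}

\subsection{Particles and holes}

Let $\mu\le K-1$ be the $N$-th eigenvalue of $h$, counted with spin. Put $P=\one(h\le\mu)$, $Q=1-P$, $\rho_P(x)=P(x,x)$ and $\Pi_\delta=\Pi\,\one(|h-\mu|\le\delta)$. Proposition~\ref{free} gives, for $\delta\ge\alpha$,
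\begin{equation}\label{dos}
\|\rho_P-\varrho\|_\infty\le C\alpha,\qquad \|\rho_P-\varrho\|_{L^1}\le CN\alpha,\qquad [\Pi_\delta]^2\le C\delta,\qquad \tr\Pi_\delta\le CN\delta .
\end{equation}
We also have
\begin{equation}\label{comm}
\|\Pi^\perp\varrho P\|\le C\eps .
\end{equation}
Indeed, $\Pi^\perp\varrho P=\int_0^\infty e^{-sh}\Pi^\perp[h,\varrho]Pe^{sh}\dd s$, where $[h,\varrho]=-\nabla\cdot(\nabla\varrho)-(\nabla\varrho)\cdot\nabla$. The integrand has norm at most $C\eps(1+s^{-1/2})e^{-s}$.

The operators $p_\sigma(x)=c_\sigma(Q\Pi,x)$ and $q_\sigma(x)=c_\sigma(P,x)^*$ annihilate particles and holes, and they all anticommute. For a normalized $\Psi\in\fH_N$, define $\cE$ and $\delta$ by
\[
\Big\langle\Psi,\sum_jh_j\Psi\Big\rangle=E_h+N\cE,\qquad \delta=\sqrt{\cE}+\alpha .
\]
Then $N\cE$ is the expected number of particles above $\mu$ and of holes below $\mu$, each counted with the weight $|h-\mu|$. We write
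\[
P_s=Pe^{s(h-\mu)},\qquad Q_s=Qe^{-s(h-\mu)},\qquad
Y(s)=\re\big\langle(P_s\otimes P_s)\psi_{\up\dn}(0),(Q_s\otimes Q_s)\psi_{\up\dn}(0)\big\rangle .
\]
We define $Y^<(s)$ in the same way, with $Q_s\Pi$ in place of $Q_s$.

\begin{lemma}[Low frequencies]\label{wick}
Let $\Psi$ be normalized, with $\delta\le1$ and $\|\Pi^\perp\psi_1\|\le Ca\sqrt N$. Put $\Lambda=\log(1/\alpha)$. Then
\begin{gather}
\|Q\psi_1\|+\|q_\sigma\Psi\|\le C\sqrt{N\delta},\qquad |Y^<(0)|+\Big|\tfrac12\|\phi\|^2-\int\varrho^2\Big|\le CN\delta\Lambda,\label{exc}\\
\tfrac12\|\phi\|^2-\int\varrho|\psi_1|^2=-\int\varrho^2+2Y^<(0)+O(N\delta^{3/2}\Lambda).\label{low}
\end{gather}
\end{lemma}
\begin{proof}
There are at most $CN\delta$ excitations with $|h-\mu|\le\delta$, by \eqref{dos}. There are at most $N\cE/\delta\le N\delta$ others. This is the first bound.

Let $d,d'$ be any two of the operators $p_\sigma,q_\sigma$. Decompose $d=\sum_jd_j$ according to $|h-\mu|\le\delta$ for $j=0$, and $2^{j-1}\delta<|h-\mu|\le2^j\delta$ for $1\le j\le C\Lambda$. The operator $d_j(x)$ has norm at most $C(2^j\delta)^{1/2}$, and $\|d_j\Psi\|^2\le CN\delta2^{-j}$. In $d_i(x)d'_j(x)\Psi$, let the factor with the larger index act first. This gives the bound $C\sqrt N\delta\,2^{-|i-j|/2}$, and hence
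\begin{equation}\label{dd}
\|dd'\Psi\|\le C\sqrt N\delta\Lambda .
\end{equation}

At each point, $c_\sigma(\Pi,x)^*c_\sigma(\Pi,x)=\rho_P+m_\sigma$, where
\[
m_\sigma=p_\sigma^*p_\sigma-q_\sigma^*q_\sigma+q_\sigma p_\sigma+p_\sigma^*q_\sigma^* .
\]
Therefore $\frac12\|\phi\|^2=\int\langle(\rho_P+m_\up)(\rho_P+m_\dn)\rangle$, the expectation being taken in $\Psi$. By \eqref{dd},
\[
\Big|\int\varphi\langle m_\sigma\rangle\Big|\le CN\delta\Lambda\big(\|\varphi\|_\infty+N^{-1/2}\|\varphi\|_{L^2}\big).
\]
The product $m_\up m_\dn$ can be normal ordered without contractions. The terms with four annihilators or four creators add up to $2Y^<(0)$. This is $O(N\delta\Lambda)$, because $\int\rho_P\le CN$. The terms with one or three annihilators are $O(N\delta^{3/2}\Lambda)$, and those with two are $O(N\delta^2\Lambda^2)$. The latter is also $O(N\delta^{3/2}\Lambda)$ if we count the dyadic shells by $C\log(2/\delta)$. Together with \eqref{dos}, this proves \eqref{exc}.

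Finally, write $\psi_1=P\psi_1+Q\Pi\psi_1+\Pi^\perp\psi_1$ and use \eqref{comm}. We obtain
\[
\int\varrho|\psi_1|^2=\int\varrho\,\langle2\rho_P+m_\up+m_\dn\rangle+O\big(Na(\sqrt\delta+\eps+a)\big).
\]
After subtraction, the terms linear in $m_\sigma$ carry the factor $\rho_P-\varrho$, and $\rho_P^2-2\varrho\rho_P=(\rho_P-\varrho)^2-\varrho^2$. So \eqref{low} follows from \eqref{dos}.
\end{proof}

\begin{lemma}[A priori bound]\label{apriori}
Every ground state of $H_N[v]$ satisfies $\delta\le C\alpha^{7/10}$.
\end{lemma}
\begin{proof}
Let $\Psi_0$ be a Slater determinant of the $N$ lowest orbitals of $h$. It has $\cE=0$ and $\psi=\psi^<$, so it satisfies \eqref{flat}. Comparing energies with $\Psi_0$ shows that a ground state has $\cE\le Ca$. Thus Lemma~\ref{wick} and \eqref{flat} apply to both states, and give for each of them
\[
\langle H_N[v]\rangle=E_h+N\cE-g_v\int\varrho^2+O\big(Na(\alpha^{2/5}+\delta\Lambda)\big).
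\]
For the ground state, it follows that $\cE\le C\alpha(\alpha^{2/5}+\Lambda\sqrt{\cE})$. Hence $\cE\le C\alpha^{7/5}$.
\end{proof}

From now on $\Psi$ is a ground state. The error in \eqref{low} is then $O(N\alpha^{21/20}\Lambda)=o(N\alpha)$. Note also that $b^2=o(\alpha)$.

\subsection{High frequencies}

Let $T_s=e^{-s(h_x+h_y-2\mu)}$. Let $\Theta_1,\Theta_2$ be bounded functions of $(h_x,h_y)$ with $\Theta_1=\Theta\Theta_1$. We have $(h_x+h_y)\psi=-\cJ-\cM\psi$, and $\cM$ is self-adjoint and acts only on $\fH_{N-2}$. Therefore, for $s>0$,
\begin{equation}\label{transport}
\frac{\mathrm d}{\mathrm ds}\big\langle T_{-s}\Theta_1\psi(0),T_s\Theta_2\psi(r)\big\rangle
=\big\langle T_{-s}\Theta_1\psi(0),T_s\Theta_2\cJ(r)\big\rangle-\big\langle T_{-s}\Theta_1\cJ(0),T_s\Theta_2\psi(r)\big\rangle .
\end{equation}
This holds for each spin component. The scalar product on the left is continuous at $s=0$, since $\psi\in H^2$.

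\begin{lemma}[Renormalization of the contact]\label{renorm}
Let $0<\tau\le1$ and $\omega_\tau=\int_\tau^\infty(8\pi s)^{-3/2}\dd s$. Then
\[
\cC-\int\varrho|\psi_1|^2=-\int\varrho^2+2Y(\tau)+2g_v\omega_\tau\int\varrho^2+O(Na\tau^{1/4})+o_\tau(N\alpha).
\]
\end{lemma}
\begin{proof}
Step 1. Let $Z(s,r)=\re\langle T_{-s}\psi^<(0),T_s\xi(r)\rangle$, and apply \eqref{transport} with $\Theta_1=\Theta$ and $\Theta_2=1-\Theta$. By Lemma~\ref{source}, for $s\le1$,
\[
\partial_sZ=\re\langle T_{-s}\psi^<(0),T_s(v\psi)(r)\rangle+O(Nas^{-3/4}).
\]
We make three replacements in this scalar product. The kernel of $T_s$ is $(1+O(s))\gamma_{s/2}(X-X')\gamma_{2s}(r-r')$. Both $T_{-s}\psi^<(0)$ and $\gamma_{s/2}*\phi$ differ from $\phi$ by $O(s\sqrt N)$ in norm. Since $\gamma_{2s}\le Cs^{-3/2}$ and $\int v\|\psi(\cdot)\|\le Ca\sqrt N$, the replacements cost $O(Nas^{-1/2})$. Hence
\[
Z(0,r)=Z(\tau,r)-\int_0^\tau\big(\gamma_{2s}*(v\zeta)\big)(r)\dd s+O(Na\tau^{1/4}).
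\]

We average this identity over $|r|=R$, using the following facts.
\begin{itemize}
\item We have $\zeta(r)=\re\langle\phi,\psi^<(r)\rangle+Z(0,r)$. The mean of the first term is $\|\phi\|^2+O(Nb^2)$, by the bound on $\Delta_r\psi^<$.
\item By \eqref{pauli} and \eqref{high}, $T_\tau\xi(r)$ and its gradient in $r$ are $O_\tau(a\sqrt N)$. So $Z(\tau,0)=O_\tau(Na)$ and $Z(\tau,r)=Z(\tau,0)+O_\tau(Nab)$.
\item On $B_{3b}$, $\int_0^\tau\gamma_{2s}\dd s=\Gamma-\omega_\tau+O_\tau(b^2)$.
\item By Lemma~\ref{contact}, $\int v\zeta=g_v\cZ+O(Nab^2)$. By Newton's theorem, the mean of $\Gamma*(v\zeta)$ is therefore $a_v\cZ/R+O(Nab)$.
\end{itemize}
Since $\bar\zeta(R)=(1-a_v/R)\cZ$, the terms $a_v\cZ/R$ cancel, and we find
\[
\cZ=\|\phi\|^2+Z(\tau,0)+g_v\omega_\tau\cZ+O(Na\tau^{1/4})+O_\tau(Nb^2).
\]
By \eqref{exc}, this implies $\cZ=2\int\varrho^2+o_\tau(N)$. Thus
\begin{equation}\label{CZ}
\cC=\tfrac12\|\phi\|^2+Z(\tau,0)+2g_v\omega_\tau\int\varrho^2+O(Na\tau^{1/4})+o_\tau(N\alpha).
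\end{equation}

Step 2. In $Z(\tau,0)$, only the spin components $\up\dn$ and $\dn\up$ contribute, and they contribute equally. Replacing $T_{-\tau}\psi^<$ by $(P_\tau\otimes P_\tau)\psi$ costs $O_\tau(Na\sqrt\delta)$. We decompose
\[
1-\Theta=(Q\otimes Q-Q\Pi\otimes Q\Pi)+\Pi^\perp\otimes P+P\otimes\Pi^\perp .
\]
The first part gives $2Y(\tau)-2Y^<(\tau)$. In the second part we insert
\[
c_\dn(P_\tau,X)^*c_\dn(P_{-\tau},X)=\rho_P(X)-c_\dn(P_{-\tau},X)c_\dn(P_\tau,X)^* .
\]
The term with $\rho_P$ is at most $C\sqrt N\|P\rho_P\Pi^\perp\|\,\|\Pi^\perp\psi_1\|\le CNa\alpha$, by \eqref{dos} and \eqref{comm}. In the other term, a hole annihilator acts on the left copy of $\Psi$ and $\Pi^\perp$ acts on the right copy. It is therefore $O(Na\sqrt\delta)$. The third part is symmetric to the second. Finally, \eqref{transport} and \eqref{s2eq} give $Y^<(\tau)=Y^<(0)+O(Na\tau)$. We insert these estimates in \eqref{CZ} and use \eqref{low}.
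\end{proof}

\subsection{The Huang--Yang term}

For $\rho\ge0$, put $k_F=(6\pi^2\rho)^{1/3}$. Let $P_s^\rho(y)$ and $Q_s^\rho(y)$ be the convolution kernels of the Fourier multipliers $\one_{|k|\le k_F}e^{s(k^2-k_F^2)}$ and $\one_{|k|>k_F}e^{-s(k^2-k_F^2)}$. We define
\[
\Phi_s(\rho)=\int P_s^\rho(y)^2Q_s^\rho(y)^2\dd y .
\]
For bounded $\rho$ and $s\ge1$ we have $\Phi_s(\rho)\le Cs^{-3}$, and $\Phi_s(0)=0$.

\begin{lemma}[Pair excitations]\label{pairs}
For fixed $\tau>0$,
\[
Y(\tau)=-g_v\int_\tau^\infty\!\!\int\Phi_s(\varrho(X))\dd X\dd s+o_\tau(N\alpha).
\]
\end{lemma}
\begin{proof}
We use \eqref{transport} with $\Theta_1=P\otimes P$ and $\Theta_2=Q\otimes Q$.

Step 1: large $s$. Let $1\le s\le\alpha^{-1/2}$. By \eqref{dos}, $[P_s]^2+[Q_s]^2\le C/s$ and $\tr P_s^2\le CN/s$. Hence
\[
\|(P_s\otimes P_s)\psi(0)\|\le\frac{C\sqrt N}{s},\qquad \|(Q_s\otimes Q_s)\psi(0)\|\le C\sqrt{\frac{N\delta}s},\qquad \|(A\otimes A)\cJ(0)\|\le Ca\sqrt{\frac Ns}
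\]
for $A=P_s$ or $Q_s$. Since $\delta\le C/s$, we get $|Y'(s)|\le CNas^{-3/2}$ and $|Y(\alpha^{-1/2})|\le CN\alpha^{11/10}$. It is therefore enough to prove that, locally uniformly in $s>0$,
\begin{equation}\label{Yprime}
Y'(s)=g_v\iint P_s(X,X')^2Q_s(X,X')^2\dd X\dd X'+o(Na).
\end{equation}
Indeed, by Proposition~\ref{free}, the double integral equals $\int\Phi_s(\varrho)+o(N)$. Constants may now depend on $s$. The last term of \eqref{transport} is $O(Na\sqrt\delta)$. In the other term we write $\cJ=v\psi+\cJ'$.

Step 2: the term $v\psi$. The kernel of $Q_s\otimes Q_s$ that acts on $v(r')\psi(r')$ is
\[
Q_s(X,X'+r'/2)\,Q_s(X,X'-r'/2).
\]
By the Schur test and the bound on $\nabla Q_s$, it differs from $Q_s(X,X')^2$ by an operator of norm $O(b)$. By \eqref{flat} and \eqref{exc},
\begin{equation}\label{PP}
\|\psi(r')-(P\otimes P)\psi(0)\|=o(\sqrt N)\qquad\text{for }|r'|\le b .
\end{equation}
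Up to $o(Na)$, we are left with
\[
g_v\re\iint Q_s(X,X')^2\Big\langle\prod_{\sigma=\up,\dn}\big(P_s(X,X')-q_\sigma(X')^*c_\sigma(P_s,X)^*\big)\Big\rangle\dd X\dd X' .
\]
The product of the two kernels $P_s$ gives the main term of \eqref{Yprime}. In each other term, a hole annihilator acts on both copies of $\Psi$. These terms are $O(Na\delta)$ by \eqref{exc} and the Schur test.

Step 3: the term $\cJ'$. By symmetry, it suffices to treat $W(x)\psi$. The part $g_v\varrho(x)$ gives $O(Na\sqrt\delta)$, since $Q_s$ acts directly on the variable $y$ of $\psi$. The remaining part equals, up to a sign,
\begin{equation}\label{threebody}
\re\sum_\sigma\iint v(x-z)\big\langle c_\sigma(z)\Psi,\ \mathbb B(x)\,c_\sigma(z)c_\up(x)\Psi\big\rangle\dd x\dd z,\qquad \mathbb B(x)=\int Q_s(X,x)\,(d_1d_2d_3)(X)\dd X ,
\end{equation}
where $d_1(X)=c_\up(P_s,X)^*$, $d_2(X)=c_\dn(P_s,X)^*$ and $d_3(X)=c_\dn(Q_s,X)$.

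We first show that $\|\mathbb B(x)\|\le C$, by an anticommutator argument of the type used in \cite{CHN}. The $d_i$ anticommute, and $\{d_i(X),d_j(X')^*\}=\delta_{ij}A_i(X,X')$ with $A_i$ smoothing. Normal order $\mathbb B\mathbb B^*$. The term without contraction is $-\mathbb B^*\mathbb B$. In a unit vector $\Xi$, a term with one contraction has expectation $\pm\langle F,A_iF\rangle$, where $F(X)=Q_s(X,x)(d_jd_l)(X)\Xi$ is bounded in $L^2$. The terms with two or three contractions are bounded by the Schur test. Thus $\mathbb B\mathbb B^*+\mathbb B^*\mathbb B\le C$.

Now fix $x-z\in B_b$. By \eqref{PP} and the bound on $\nabla_X\phi$, we may replace $c_\sigma(z)c_\up(x)\Psi$ by $q_\sigma(x)^*q_\up(x)^*\Psi$. The error is $o(\sqrt N)$ in $L^2(\mathrm dx)$. Next, we move $\mathbb B(x)$ to the right of the two bounded operators $q^*$. In the term without contraction we use $\|\mathbb B\Psi\|\le\|Q_s\|\,\|d_1d_2d_3\Psi\|\le C\sqrt{N\delta}$. The other terms are bounded pointwise by
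\[
C\int|Q_s(X,x)|\,|P_s(X,x)|\,|d_3(X)\Psi|\dd X ,
\]
which is $O(\sqrt{N\delta})$ in $L^2(\mathrm dx)$. Since $\int v\le Ca$, the expression \eqref{threebody} is $o(Na)$. This proves \eqref{Yprime}.
\end{proof}

\subsection{Conclusion}\label{concl}

\begin{proof}[Proof of Propositions~\ref{soft} and~\ref{micro}]
Let $g_t=g_{tv_0}$ and $I_\tau(\rho)=\omega_\tau\rho^2-\int_\tau^\infty\Phi_s(\rho)\dd s$. We have $\dot g_t=\int v_0f^2$ and $\int_{B_R}F_{v_0}\le Cb^2\dot g_t$. The Hellmann--Feynman formula and Lemmas~\ref{contact}, \ref{renorm} and \ref{pairs} give, for almost every $t$,
\begin{align}
\frac{\mathrm d}{\mathrm dt}E[tv_0]&=\dot g_t\Big(\cC-\int\varrho|\psi_1|^2+O(Nb^2)\Big)\notag\\
&=\dot g_t\Big(-\int\varrho^2+2g_t\int I_\tau(\varrho)+O(Na\tau^{1/4})+o_\tau(N\alpha)\Big).\label{HF}
\end{align}
Put $D=|k+p|^2-|k|^2+|k'-p|^2-|k'|^2$. By Plancherel's formula,
\[
(8\pi)^2I_\tau(\rho)=\frac1{8\pi^7}\int_{\R^3}\dd p\iint_{|k|,|k'|\le k_F}\Big(\frac{e^{-2\tau p^2}}{2p^2}-\frac{e^{-\tau D}}{D}\one_{|k+p|>k_F}\one_{|k'-p|>k_F}\Big)\dd k\dd k' .
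\]
For large $p$, the inner integral is $O(|p|^{-4})$ uniformly in $\tau$. Indeed, the part of $D$ that is linear in $p$ is odd in $(k,k')$. We can therefore let $\tau\to0$, using monotone convergence for bounded $p$. At $\tau=0$ this is the Huang--Yang integral, whose value is
\[
\tfrac{48}{35}(11-2\log2)(6\pi^2)^{1/3}\rho^{7/3}=c_{\rm HY}(2\rho)^{7/3};
\]
see \cite{GHNS1} and \cite[Section 1]{GHNS2}. The convergence is uniform for bounded $\rho$, since $I_\tau(\rho)=\rho^{7/3}I_{\tau\rho^{2/3}}(1)$. We integrate \eqref{HF} over $t$, let $\alpha\to0$, and then let $\tau\to0$. This gives Proposition~\ref{soft}. Proposition~\ref{micro} follows from Propositions~\ref{univ}, \ref{soft} and \ref{free}(2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We return to the trap $V$ of \eqref{H}, and first assume that $w$ is bounded. In units of $\hbar$, the trap becomes $V(\hbar\,\cdot)$. The interaction becomes $v=\ell^{-2}w(\cdot/\ell)$ with $\ell=N^{1/3-\beta}$, so $a=\ell a_w$.

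Let $C_1$ be the maximum of $V$ on a ball of volume $1/2$. Choose a smooth nondecreasing function $T$ with $T(s)\le s$, $T(s)=s$ for $s\le K+2$, and $T(s)=K+3$ for $s\ge K+4$. Then $T(V(\hbar\,\cdot))$ satisfies \eqref{A} with $\eps=C\hbar$, and $2\varrho=\rho^{\TF}(\hbar\,\cdot)$. The true energy lies between the energy for this truncated potential and the Dirichlet energy on $\Omega$. By Lemma~\ref{agmon}, the truncation changes $E(N)$ and $E_0(N)$ by $O(Ne^{-1/\eps})$. For large $N$, $v$ is admissible. Since $B_j[2\varrho]=NB_j[\rho^{\TF}]$ and $Na\theta\le CN^{1-\beta}\log N$, Proposition~\ref{micro} gives the theorem.

For general $w$, apply this to $\min\{w,n\}$. The errors are uniform for large $n$. Let $n\to\infty$ at fixed $N$. The scattering lengths and the ground state energies increase to those of $w$, by monotone convergence of quadratic forms and compactness of the resolvent.
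\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainTF}]
If $V\in W^{2,\infty}_{\rm loc}$, we can choose $\eps=C\hbar$ so that the Hessian of the truncated potential is bounded by $\eps^2$. The estimate on $E_0(N)$ is then Proposition~\ref{free}(4). Together with Theorem~\ref{main}, it gives \eqref{two} and \eqref{three} in the stated ranges.

Let $V=1+|x|^2$. The eigenvalues are $1+\hbar(2n+3)$, with multiplicity $(n+1)(n+2)$ including spin. For closed shells, $3N=y^3-y$ with $y$ an integer, and
\[
E_0(N)=N+\tfrac\hbar2(y^4-y^2),\qquad NE^{\TF}=N+\tfrac\hbar2(y^3-y)^{4/3}.
\]
Along this sequence, Theorem~\ref{main} gives, for $\beta>2/3$,
\[
E(N)-NE^{\TF}-a_wB_1[\rho^{\TF}]N^{4/3-\beta}=\big(3^{2/3}/6+o(1)\big)N^{1/3}.
\]
This contradicts \eqref{three}. It also contradicts \eqref{two} if $\beta\ge1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
The thermodynamic limit exists, can be computed with Dirichlet conditions, and is convex in the density \cite{Ruelle}. It is therefore continuous at low density. We rescale to unit density, which turns the interaction into $v=\ell^{-2}w(\cdot/\ell)$ with $\ell=\rho^{1/3}$. Let $E^D(N,L)$ be the Dirichlet energy in a cube of side $L$. Take $L=N^{1/3}$ and
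\[
V_m(x)=\min\big\{K+3,\ m\operatorname{dist}(x/L,[0,1]^3)\big\},\qquad m\ge K+2 .
\]
This potential satisfies \eqref{A} with $C_1=0$, $C_0=27$ and $\eps=m/L$. For bounded $w$, Lemma~\ref{agmon} gives
\[
E^D\big(N,(1+C/m)L\big)-CNe^{-L/m}\le E[v]\le E^D(N,L).
\]
We insert Proposition~\ref{micro}, and use Proposition~\ref{free}(4) for $E_0$. As above, the two resulting bounds on Dirichlet energies extend to unbounded $w$. Divide by $N$, let $N\to\infty$, and then let $m\to\infty$. The density $2\varrho(L\,\cdot)$ converges boundedly to $\one_{[0,1]^3}$, and the error $o(a^2)$ is uniform in $m$. We obtain
\[
\rho^{-5/3}e(\rho)=\tfrac35(3\pi^2)^{2/3}+2\pi a_w\ell+c_{\rm HY}a_w^2\ell^2+o(\ell^2),
\]
which is \eqref{HY}.
\end{proof}

\appendix
\section{Appendix: Semi-classical estimates}\label{app}

The next lemma combines multiplier identities for the Helmholtz equation, of the kind used in \cite{PV}, with the contour formula of Pleijel \cite{Pleijel}. The notation in its proof is local.

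\begin{lemma}[Pointwise Weyl law]\label{weyl}
Let $0\le U\le C$, $|\nabla U|\le\eps$ and $0\le\mu\le C$. Put $H=-\Delta+U$ on $\R^3$ and $m=\mu-U(x)$. Then
\begin{equation}\label{w1}
\big|\one(H\le\mu)(x,x)-(6\pi^2)^{-1}m_+^{3/2}\big|\le C\eps\log(1/\eps).
\end{equation}
If in addition $|\nabla^2U|\le\eps^2$ and $m\ne0$, then, with $\Lambda=\eps^2+|\nabla U(x)|^2|m|^{-1/2}$,
\begin{equation}\label{w2}
\big|(\mu-H)_+(x,x)-(15\pi^2)^{-1}m_+^{5/2}\big|\le C\Lambda\log(1/\eps).
\end{equation}
\end{lemma}
\begin{proof}
Step 1: the Green function. Take $x=0$ and put $\tilde U=U-U(0)$. For $z$ in a bounded set with $\eta=\im z>0$, write $z-U(0)=k^2$ with $\kappa=\im k>0$. Then $\eta=2\kappa\re k$. Let $u=(H-z)^{-1}\delta_0$ and $u_0=e^{ikr}/(4\pi r)$, where $r$ is the distance to the origin. The function $u-u_0=-(H-z)^{-1}\tilde Uu_0$ is $C^1$, belongs to $H^2$ and decays exponentially. We set
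\[
D=(u-u_0)(0),\qquad G_0=\frac{ik}{4\pi},\qquad G=G_0+D .
\]
Let $\mathrm de$ be the spectral measure of $H$ at the point $0$. The resolvent identity gives
\[
G(z)=c+\int\Big(\frac1{\lambda-z}-\frac1{\lambda+1}\Big)\dd e(\lambda)
\]
with $c$ real. In particular, $\im G=\eta\|u\|^2$. The same representation holds for $G_0$, with the spectral measure of $-\Delta+U(0)$.

If $\operatorname{dist}(z,\R_+)\ge1$, we use
\[
D=-\int\tilde Uu_0^2+\int\tilde Uu_0\,(H-z)^{-1}\tilde Uu_0 .
\]
This is $O(\eps)$. Under the second hypothesis it is $O(\eps^2)$, because the linear part of $\tilde U$ is odd.

Step 2: multiplier identities. Put $\varphi=ru$ and $\cD=\varphi_r-ik\varphi$. Let $\vec\cD=\nabla\varphi-ik\varphi\,\omega$, where $\omega$ is the unit radial vector. In Steps 2 and 3, integrals and norms refer to the measure $\mathrm dr\,\mathrm d\omega$. We have
\begin{equation}\label{radial}
-\varphi_{rr}-r^{-2}\Delta_\omega\varphi+\tilde U\varphi=k^2\varphi ,
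\end{equation}
with $\varphi=1/(4\pi)$ and $\varphi_r=G$ at $r=0$, and $\nabla_\omega\varphi=O(r^2)$. Multiply \eqref{radial} by $\overline\cD$, take the real part and integrate. With $\mathcal A=\int r^{-3}|\nabla_\omega\varphi|^2$, this gives
\[
2\pi|D|^2+\kappa\|\vec\cD\|^2+\mathcal A=\int\big(\tfrac12U_r-\kappa\tilde U\big)|\varphi|^2 .
\]
Away from the origin, $\operatorname{div}\im(\bar u\nabla u)=-\eta|u|^2$. For a real locally Lipschitz $F$ of polynomial growth with $F(0)=0$, it follows that
\begin{equation}\label{flux}
\eta\int F|\varphi|^2=\re k\int F_r|\varphi|^2+\im\int\bar\varphi\,\nabla F\cdot\vec\cD .
\end{equation}
Take $F=\tilde U$ and put $M=\|\,|\nabla U|\varphi\|$. The right side of the first identity is then at most $M\|\vec\cD\|/(2\re k)$. Hence
\begin{equation}\label{somm}
\|\vec\cD\|\le\frac M\eta,\qquad 2\pi|D|^2+\mathcal A\le\frac{M^2}{2\eta\re k}.
\end{equation}
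Since $M^2\le\eps^2\|\varphi\|^2$ and $\eta\|\varphi\|^2=\im G\le\re k+|D|$, we obtain
\begin{equation}\label{D1}
|D|\le C\eps/\eta\qquad\text{if }\eta\re k\ge\eps .
\end{equation}

Step 3: second order. Assume $|\nabla^2U|\le\eps^2$, $\re z=\mu$ and $\eta^2\re k\ge C_2\Lambda$, with $C_2$ large. Then $\eta\ge\eps$ and $\eps^2\le\eta^2|k|$. By \eqref{flux} with $F=r^2$, and by \eqref{somm},
\[
\|r\varphi\|\le\frac2\eta\|\varphi_r\|\le\frac C\eta\|\varphi\| .
\]
Since $|k|^2\ge|m|$, it follows that
\[
M^2\le C\big(|\nabla U(0)|^2+\eps^4\eta^{-2}\big)\|\varphi\|^2\le C|k|\Lambda\|\varphi\|^2 .
\]
Now multiply \eqref{radial} by $\varphi_r$, without conjugation, and integrate:
\[
2\pi(G^2-G_0^2)=\frac12\int U_r\varphi^2-\int r^{-3}\nabla_\omega\varphi\cdot\nabla_\omega\varphi .
\]
From $2ik\varphi^2=\partial_r\varphi^2-2\varphi\cD$ we get
\[
2ik\int U_r\varphi^2=-\int U_{rr}\varphi^2-2\int U_r\varphi\cD .
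\]
There is no boundary term, because $U_r$ has zero spherical mean at $r=0$. With \eqref{somm} and $\eta\re k\le C|k|^2$, these identities give
\[
|D|\big(|D|+|G+G_0|\big)\le C\Big(\frac{M^2}{\eta\re k}+\frac{\eps^2\|\varphi\|^2}{|k|}\Big)\le\frac{C|k|\Lambda}{\eta^2\re k}\big(\re k+|D|\big).
\]
Since $|D|+|G+G_0|\ge|k|/(2\pi)$, we conclude for $C_2$ large that
\begin{equation}\label{D2}
|D|\le C\Lambda/\eta^2\qquad\text{if }\eta^2\re k\ge C_2\Lambda .
\end{equation}

Step 4: contour integration. Let $\mathcal S$ be the polygonal path through $-1$, $-1+i$, $\mu+i$ and $z_*=\mu+i\eta_*$. For $\lambda\ge0$ and $y=(\lambda-\mu)/\eta_*$, we have $\im\int_{\mathcal S}(\lambda-z)^{-1}\dd z=\arccot y\in(0,\pi)$. Moreover,
\[
\pi\one_{y\le0}=\arccot y-\frac y{1+y^2}+O\Big(\frac1{1+y^2}\Big),\qquad \pi(-y)_+=1-y\arccot y+O\Big(\frac1{1+y^2}\Big).
\]
Integrating against $\mathrm de$, we obtain
\begin{align*}
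\pi\,\one(H\le\mu)(0,0)&=\im\int_{\mathcal S}G\dd z-\eta_*\re G(z_*)+O\big(\eta_*\im G(z_*)\big),\\
\pi\,(\mu-H)_+(0,0)&=\im\int_{\mathcal S}(\mu-z)G\dd z+O\big(\eta_*^2\im G(z_*)\big).
\end{align*}
Real constants in $G$ do not contribute to these formulas. We subtract the same formulas for $G_0$. On the first two segments of $\mathcal S$ we use Step 1. On the last one, $\re k$ increases with $\eta$.

For \eqref{w1}, we choose $\eta_*$ by $\eta_*\re k=\eps$ and use \eqref{D1}. For \eqref{w2}, we choose it by $\eta_*^2\re k=C_2\Lambda$ and use \eqref{D2}. If this last choice gives $\eta_*>1$, then $\Lambda\ge c$ and \eqref{w2} is trivial. In both cases $\eta_*\ge c\eps$, so the last segment produces a factor $\log(1/\eps)$.
\end{proof}

\begin{proposition}[The free gas]\label{free}
Assume \eqref{A}, and use the notation of Sections~\ref{s2} and~\ref{s4}.
\begin{enumerate}
\item The bounds \eqref{dos} hold.
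\item We have
\[
E_h=E_0+2g\int\varrho^2+a^2\Big(B_2[2\varrho]-c_{\rm HY}\int(2\varrho)^{7/3}\Big)+O\big(Na(a^{3/2}+\theta)\big).
\]
\item Locally uniformly in $s>0$, $\iint P_s(X,X')^2Q_s(X,X')^2\dd X\dd X'=\int\Phi_s(\varrho)+o(N)$.
\item The Thomas--Fermi energy $\int\frac35(3\pi^2)^{2/3}(2\varrho)^{5/3}+2V\varrho$ differs from $E_0$ by $O(N\theta)$. If $|\nabla^2V|\le\eps^2$, the difference is $O(N\eps\theta)$.
\end{enumerate}
\end{proposition}
\begin{proof}
Step 1. For $0\le g'\le g$, let $\mu'$ be the $N$-th eigenvalue of $h'=h_0+g'\varrho$, counted with spin. By Lemma~\ref{add}, $\mu'\le K-1$. By Lemma~\ref{agmon}, the eigenfunctions of $h'$ with eigenvalue at most $K$ have mass $O(e^{-1/\eps})$ outside $\Omega$. Integrating \eqref{w1} over $\Omega$ gives, for $\lambda\le K$,
\begin{equation}\label{count}
\tr\one(h'\le\lambda)=\frac1{6\pi^2}\int(\lambda-V-g'\varrho)_+^{3/2}+O(N\theta).
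\end{equation}
By taking limits, \eqref{w1} and \eqref{count} also hold with a strict inequality in the projection. At $\lambda=\mu'$, the main term is therefore $N/2+O(N\theta)$.

Put $\chi=(4\pi^2)^{-1}(\mu_0-V)_+^{1/2}$. Since $\chi\ge c\varrho$, we have $\int\chi\ge cN$, and hence $|\mu'-\mu_0|\le C\alpha$. With \eqref{w1} and \eqref{count}, this proves the first statement.

Step 2. The function $s_+^{3/2}$ has a $\frac12$-H\"older derivative. The densities of $\one(h'<\mu')$ and $\one(h'\le\mu')$ are therefore both equal to
\[
\varrho+\chi\,(\mu'-\mu_0-g'\varrho)+O(a^{3/2}+\theta).
\]
The constraint on the number of particles gives $\mu'-\mu_0=g'\int\chi\varrho\big/\!\int\chi+O(a^{3/2}+\theta)$. By the Hellmann--Feynman formula, the sum of the $N$ lowest eigenvalues of $h'$ has, for almost every $g'$, the derivative
\[
2\int\varrho^2-2g'\left(\int\chi\varrho^2-\frac{\big(\int\chi\varrho\big)^2}{\int\chi}\right)+O\big(N(a^{3/2}+\theta)\big).
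\]
We integrate over $g'$ and insert $\chi=(4\pi^2)^{-1}(6\pi^2\varrho)^{1/3}$. This proves the second statement.

Step 3. Let $h^X=-\Delta+V(X)+g\varrho(X)$. We claim that
\[
\big\|\big(F(h)-F(h^X)\big)\delta_X\big\|\to0\quad\text{uniformly in }X,
\]
for the two functions $F$ that define $P_s$ and $Q_s$. For $F(\lambda)=(\lambda-z)^{-1}$, the norm is $O_z(\eps)$ by the resolvent identity. Linear combinations of resolvents are dense in the continuous functions vanishing at infinity, and $\|(h+1)^{-1}\delta_X\|\le C$. The claim thus extends to all continuous $F$ such that $(1+\lambda)F(\lambda)\to0$. Smoothing the jump at $\mu$ over an interval of length $\delta$ costs $C\sqrt{\delta+\alpha}$, by \eqref{dos}. This proves the claim, and compactness makes it uniform in $\mu$ and locally uniform in $s$.

All kernels involved are bounded in $L^2$ and in $L^\infty$. The density of $\one(h^X\le\mu)$ is $\varrho(X)+O(\alpha)$, and $\Phi_s$ is continuous. Hence the integral over $X'$ equals $\Phi_s(\varrho(X))+o(1)$. The points $X\notin\Omega$ contribute at most $C\int_{\Omega^c}\rho_P=o(N)$. This proves the third statement.

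Step 4. The two energies in the last statement are the maxima over $\lambda\in[0,K]$ of
\[
\lambda N-2\tr(\lambda-h_0)_+\qquad\text{and}\qquad\lambda N-\frac2{15\pi^2}\int(\lambda-V)_+^{5/2}.
\]
Integrating \eqref{count} in $\lambda$ gives the error $O(N\theta)$. If $|\nabla^2V|\le\eps^2$, we instead integrate \eqref{w2} over $\Omega$. By continuity, it suffices to consider those $\lambda$ for which $\{V=\lambda\}$ is a null set. Put $F(s)=\int_s^{K+2}|\lambda-t|^{-1/2}\dd t$ for $s\le K+2$, and $F(s)=0$ otherwise. An integration by parts gives
\[
\int_\Omega\frac{|\nabla V|^2}{|\lambda-V|^{1/2}}=\int F(V)\Delta V\le CN\eps^2 .
\]
The error is thus $O(N\eps\theta)$.
\end{proof}

\end{document}
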